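\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,scale={0.74,0.76}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\title[Reinforced walks and random forests]{Reinforced walks and random forests\\ on transient graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{arboreal gas, effective resistance, random environment, reinforced random walk}
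\subjclass[2020]{Primary: 60K35; Secondary: 60K37, 82B43, 05C05}

\begin{document}

\begin{abstract}
We prove that the edge-reinforced random walk and the vertex-reinforced jump process have a transient phase, and that the arboreal gas has a percolating phase, on every graph with bounded effective resistance to infinity. On a vertex-transitive graph, each model therefore has a phase transition exactly when simple random walk is transient. The criteria are explicit. On $\Z^d$ with $d\geq4$, they show that the walk of Coppersmith and Diaconis with unit initial weights is transient and that the uniformly random forest percolates. We also show that the arboreal gas on $\Z^d$ has its threshold at $(1+o(1))/(2d)$ as $d\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a connected, locally finite graph with positive weights $W=(W_e)_{e\in E}$. We consider three models on $(G,W)$. The \textit{edge-reinforced random walk} (ERRW) leaves its current vertex along an edge $e$ with probability proportional to $W_e$ plus the number of earlier crossings of $e$. The \textit{vertex-reinforced jump process} (VRJP) jumps along an edge $e$ to a neighbor $j$ at rate $W_e(1+\ell_j)$, where $\ell_j$ is the time spent at $j$ so far. We call either process \textit{transient} if, from any starting point, it almost surely visits each vertex finitely often. Finally, for finite $G$, the \textit{arboreal gas} is the law
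\begin{equation}\label{eq:gas}
 \bP_G(F)=\frac{1}{Z(W)}\prod_{e\in F}W_e
\end{equation}
on cycle-free subsets $F\subseteq E$. For $W\equiv1$ it is the uniformly random forest.

If $G$ is infinite, we fix finite connected sets $V_n\uparrow V$ and obtain $G_n$ by merging $V\setminus V_n$ into one vertex $\partial$. The arboreal gas \textit{percolates} if $\liminf_n\bP_{G_n}(x\lr\partial)>0$ for all $x$. In any subsequential weak limit of $\bP_{G_n}$, this lower limit bounds from below the probability that $x$ lies in an infinite tree.

The ERRW goes back to Coppersmith and Diaconis in 1986, and Diaconis asked whether it is recurrent on $\Z^d$, the basic case being $W\equiv1$; see \cite{Pem88}. The VRJP was first studied by Davis and Volkov; see \cite{DV04}. Both processes are recurrent for small weights on graphs of bounded degree \cite{ACK14,ST15}, and both are recurrent whenever the network $(G,W)$ is recurrent \cite{Pou24}. Transience for large weights is known on regular trees \cite{Pem88,DV04}, on non-amenable graphs \cite{ACK14}, and on $\Z^d$ with $d\geq3$ \cite{ST15,DST15}. The result on $\Z^d$ rests on the multiscale analysis of Disertori, Spencer and Zirnbauer \cite{DSZ10}. By the monotonicity theorem of \cite{Pou24}, transience passes to supergraphs.

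For the arboreal gas, the transition is understood on the complete graph \cite{LP92} and on wired regular trees \cite{Eas22,RX22}, while on $\Z^2$ connection probabilities decay for all weights \cite{BCHS21}. Bauerschmidt, Crawford and Helmuth \cite{BCH24} used a renormalization group to construct a percolating phase on tori in dimension $d\geq3$.

The proofs on $\Z^d$ depend on the geometry of the lattice and need weights above an unspecified large constant. They leave open whether transience of a transitive graph is enough for a phase transition, and on which side of the transition the unweighted models lie.

\subsection{Main results}

Write $R_W$ for the effective resistance with conductances $W$, and set
\[
 R_*:=\sup_{x\in V}R_W(x\lr\infty),\qquad
 r_*:=\sup_n\max_{\{i,j\}\in E(G_n)}R^{G_n}_W(i\lr j).
\]
We have $R_W^{G_n}(x\lr\partial)\leq R_*$, so the triangle inequality gives $r_*\leq2R_*$.

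\begin{theorem}\label{T:main}
Let $(G,W)$ be an infinite, connected, locally finite weighted graph.
\begin{enumerate}[label=\roman*)]
\item\label{T:vrjp} If $3R_*<1$, then the VRJP is transient.
\item\label{T:errw} If $3R_*+2r_*<1$, and in particular if $7R_*<1$, then the ERRW is transient.
\item\label{T:gas} If $5R_*<1$, then the arboreal gas percolates, and for all $n$ and $x\in V_n$
\[
 \bP_{G_n}(x\lr\partial)\geq\frac{1-5R_*}{1-4R_*}.
\]
\end{enumerate}
\end{theorem}

This answers the first question.

\begin{corollary}\label{C:transitive}
Let $G$ be infinite and vertex-transitive, and let $W\equiv\beta$.
\begin{enumerate}[label=\roman*)]
\item If simple random walk on $G$ is transient, then for all large $\beta$ the ERRW and the VRJP are transient and the arboreal gas percolates.
\item Otherwise, none of these three properties holds for any $\beta>0$.
\end{enumerate}
\end{corollary}

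\noindent For the two walks, part ii) is the result of \cite{Pou24} quoted above.

Let $g_d$ be the expected number of visits of simple random walk on $\Z^d$ to its starting point, so that $R_d:=g_d/(2d)$ is the resistance to infinity for unit weights. It is classical that $g_3=1.51638\ldots$, $g_4=1.23946\ldots$ and $g_d\to1$; see \cite{Mon56}.

\begin{corollary}\label{C:lattice}
On $\Z^d$, $d\geq3$, with $W\equiv\beta$, the following conditions are sufficient.
\[
\begin{array}{l|c|c|c}
 & \text{general }d & d=3 & d=4\\ \hline
\text{the VRJP is transient} & \beta>3R_d & \beta\geq0.759 & \beta\geq0.465\\
\text{the ERRW is transient} & \beta>3R_d+2/d & \beta\geq1.425 & \beta\geq0.965\\
\text{the arboreal gas percolates} & \beta>5R_d & \beta\geq1.264 & \beta\geq0.775
\end{array}
\]
In particular, for every $d\geq4$ the ERRW with unit initial weights is transient and the uniformly random forest percolates.
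\end{corollary}

\noindent For the ERRW and the arboreal gas, our bounds do not reach the case $d=3$, $\beta=1$.

Our last result removes the factor $5$ in high dimension. The limiting density is the one found on the complete graph.

\begin{theorem}\label{T:high}
Consider the arboreal gas on $\Z^d$ with $W\equiv\lambda/(2d)$.
\begin{enumerate}[label=\roman*)]
\item\label{T:high_up} For all $d$ and $\lambda>0$, we have $\limsup_n\bP_{G_n}(0\lr\partial)\leq\max\{0,1-1/\lambda\}$.
\item\label{T:high_low} As $d\to\infty$, uniformly in $\lambda>0$, $n$ and $x\in V_n$,
\[
 \bP_{G_n}(x\lr\partial)\geq1-\frac1\lambda-o(1).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Transience alone cannot replace the bound on $R_*$ in Theorem~\ref{T:main}~\ref{T:gas}. Indeed, for $W\equiv\beta$ the arboreal gas is dominated by bond percolation with parameter $\beta/(1+\beta)$, and some transient trees have $p_c=1$. By the same domination, Theorem~\ref{T:main} recovers the result of Easo, Severo and Tassion \cite{EST24} that $p_c<1$ when the resistance to infinity is bounded.
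\end{remark}

\subsection{Outline and proof ideas}

Our strategy, especially in high dimension, has a parallel in the work of Makowiec \cite{Mak24} on spanning trees of the complete graph with i.i.d.\ weights. There, observables of the tree are written as effective resistances in the random environment, and these are shown to be close to the resistances of the deterministic, averaged network. The upper bound comes from an explicit flow. At high degree almost all of the resistance sits on the edges at the two terminals, whose total weight concentrates.

Each of our models has an environment $c_{ij}=W_{ij}\psi_i\psi_j$ whose density involves a power $\alpha$ of the spanning tree partition function; see Section~\ref{S:prelim}. This environment has long-range dependence, so the concentration inequalities used in \cite{Mak24} are unavailable. In Section~\ref{S:large} we rely on the identity
\[
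 \E[\psi_x^{-2}]=1+2(\alpha+1)\,\E[R_c(o\lr x)].
\]
If we send the current of the deterministic network through the random one, then its expected energy is at most $R_W(o\lr x)\max_i\E[\psi_i^{-2}]$. The same moment thus appears on both sides, and we can solve for it. Identities linking moments to resistances, combined with flow bounds, are also central to \cite{DSZ10}. The new point is that this particular identity closes without an induction on scales. For the ERRW we reduce further to a network with independent Gamma weights, which we again compare with its average.

In Section~\ref{S:high} we show that the average of $\psi$ over the neighbors of a vertex concentrates when $d$ is large. This leads to a mean-field equation and to Theorem~\ref{T:high}.

\subsection{Notation}

We delete loops but keep parallel edges, and $W_{ij}$ is the total weight between $i$ and $j$. Merging parallel edges and adding their weights affects neither the vertex sequences of the walks nor the connection probabilities of \eqref{eq:gas}. Each edge has a fixed orientation $(e^-,e^+)$, and $\nabla_eh:=h(e^-)-h(e^+)$. We abbreviate $R_c(e):=R_c(e^-\lr e^+)$. A $\mathrm{Gamma}(a)$ variable has density proportional to $s^{a-1}e^{-s}$ on $(0,\infty)$.

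\section{Preliminaries}\label{S:prelim}

Until Section~\ref{SS:proof}, the graph $G$ is finite and connected, $o\in V$ is a root, and $U:=V\setminus\{o\}$.

\subsection{Electric networks}

We use the following facts from \cite[Chapters 2 and 4]{LP16}. Given conductances $c$, let $L_c$ be the weighted Laplacian with the row and column of $o$ removed. Kirchhoff's matrix-tree theorem states that
\[
 \det L_c=D(c):=\sum_{T\text{ spanning tree}}\ \prod_{e\in T}c_e .
\]
Moreover $R_c(o\lr x)=L_c^{-1}(x,x)$, which is non-increasing in $c$ by Rayleigh's principle. Thomson's principle says that for $v\in\R^U$
\begin{equation}\label{eq:thomson}
 \ip{v}{L_c^{-1}v}=\min\Big\{\sum_e\frac{\theta_e^2}{c_e}:\ \theta\text{ has net outflow }v_i\text{ at each }i\in U\Big\}.
\end{equation}
Dirichlet's principle says that $1/R_c(o\lr x)$ is the minimum of $\sum_ec_e(\nabla_eh)^2$ over functions with $h(o)=0$ and $h(x)=1$.

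If $h$ is the voltage of the unit current from $x$ to $y$, and $\theta$ is any unit flow from $x$ to $y$, then
\begin{equation}\label{eq:pairing}
 R_c(x\lr y)=\sum_ec_e(\nabla_eh)^2=\sum_e\theta_e\nabla_eh .
\end{equation}
By the rank-one update formula for $L_c^{-1}$, raising a single conductance $c_e$ by $s$ divides $\nabla_eh$ by $1+sR_c(e)$.

\subsection{The random environment}

For $t\in\R^U$ put $t_o=0$, $\psi_i=e^{t_i}$ and $c_e=W_e\psi_{e^-}\psi_{e^+}$. For $\alpha>0$ consider the measure
\begin{equation}\label{eq:env}
 \Big(D(c)\prod_{i\in U}\psi_i^{-2}\Big)^{\alpha}
 \exp\Big(-\sum_eW_e(\cosh\nabla_et-1)\Big)\prod_{i\in U}\frac{dt_i}{\sqrt{2\pi}} .
\end{equation}
We write $\P$ for its normalization and $\E$ for the expectation. Since $G$ is connected, the density decays doubly exponentially. Hence all positive and negative moments of the $\psi_i$, and of effective resistances in $c$, are finite.

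Parts i) and ii) of the next theorem are due to Sabot and Tarr\`es \cite{ST15}; see \cite{STZ17} for the normalization $t_o=0$. Part iii) is from \cite{MR07,SZ19}.

\begin{theorem}\label{T:ST}
\leavevmode
\begin{enumerate}[label=\roman*)]
\item For $\alpha=1/2$ the measure \eqref{eq:env} has mass one. The sequence of vertices visited by the VRJP started at $o$ has the law of the random walk with conductances $c$, averaged over this measure.
\item The ERRW has the law of the sequence of vertices visited by the VRJP with independent random weights $X_e\sim\mathrm{Gamma}(W_e)$.
\item On an infinite, connected, locally finite graph, both vertex sequences are mixtures of irreducible Markov chains.
\end{enumerate}
\end{theorem}

The corresponding formula for forests is due to Bauerschmidt, Crawford, Helmuth and Swan \cite[Sections 2 and 3]{BCHS21}.

\begin{theorem}\label{T:BCHS}
For $\alpha=3/2$ the measure \eqref{eq:env} has mass $Z(W)$, and $\bP_G(o\lr x)=\E[\psi_x]$ for all $x\in V$.
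\end{theorem}

\subsection{The random potential}

For $\alpha=1/2$, the next two lemmas are known from \cite{STZ17,SZ19,Pou24}. We give the proofs for general $\alpha$. For $b\in\R^U$ let
\[
 B=\diag(b),\qquad W_U=(W_{ij})_{i,j\in U},\qquad H=B-W_U,\qquad \eta=(W_{io})_{i\in U}.
\]
Let $\Omega$ be the convex set of those $b$ for which $H$ is positive definite. On $\Omega$ the nonnegative symmetric matrix $B^{-1/2}W_UB^{-1/2}$ has spectral radius less than one, by the Perron--Frobenius theorem. Therefore
\begin{equation}\label{eq:paths}
 \Gamma:=H^{-1}=\sum_{k\geq0}(B^{-1}W_U)^kB^{-1}.
\end{equation}

\begin{lemma}\label{L:potential}
The formula $b_i=\sum_{j\in V}W_{ij}\psi_j/\psi_i$ defines a bijection $t\mapsto b$ from $\R^U$ to $\Omega$, under which
\begin{equation}\label{eq:conj}
 \psi=\Gamma\eta\quad\text{on }U,\qquad \Gamma(i,j)=\psi_i\psi_jL_c^{-1}(i,j).
\end{equation}
The image of \eqref{eq:env} is $(2\pi)^{-|U|/2}e^{\sum_eW_e}$ times the measure
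\begin{equation}\label{eq:blaw}
 1_\Omega(b)\,(\det H)^{\alpha-1}\exp\Big(-\frac12\sum_{i\in U}b_i-\frac12\ip{\eta}{\Gamma\eta}\Big)\,db .
\end{equation}
\end{lemma}

\begin{proof}
The formula for $b$ is equivalent to $H\psi=\eta$, and it gives $L_c=\diag(\psi)H\diag(\psi)$. This proves \eqref{eq:conj} and $b\in\Omega$. Conversely, if $b\in\Omega$, then $\Gamma\eta$ is strictly positive by \eqref{eq:paths} and connectivity, so the map is a bijection.

We have $\partial b_i/\partial t_j=-\psi_i^{-1}H_{ij}\psi_j$, so the absolute Jacobian is $\det H=D(c)\prod_i\psi_i^{-2}$. Finally, $\sum_{i\in U}b_i+\ip{\eta}{\psi}=2\sum_eW_e\cosh\nabla_et$.
\end{proof}

\begin{lemma}\label{L:two}
For each $x\in U$ there is a positive random variable $\kappa=\kappa_x$ such that, given $\kappa$, the variable $t_x$ has density proportional to $\exp(-\alpha t_x-\kappa\cosh t_x)$, and
\begin{equation}\label{eq:kappa}
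 \Gamma(x,x)=\frac{\psi_x}{\kappa},\qquad R_c(o\lr x)=\frac1{\kappa\psi_x}.
\end{equation}
The law of $R_c(o\lr x)$ is unchanged if the root is moved from $o$ to $x$.
\end{lemma}

\begin{proof}
Let $A=U\setminus\{x\}$ and $\zeta=(W_{ix})_{i\in A}$, and denote restrictions to $A$ by a subscript. Define
\[
 \kappa=\eta_x+\ip{\zeta}{H_A^{-1}\eta_A},\qquad s=b_x-\ip{\zeta}{H_A^{-1}\zeta}.
\]
Then $\kappa$ depends only on $b_A$, and $s$ is the Schur complement of $H_A$ in $H$. Thus $b\in\Omega$ if and only if $H_A$ is positive definite and $s>0$. In that case $\det H=s\det H_A$ and $\Gamma(x,x)=1/s$.

Solving $H\psi=\eta$ on $A$ gives $\psi_A=H_A^{-1}(\eta_A+\psi_x\zeta)$, and hence
\[
 s\psi_x=\kappa,\qquad \ip{\eta}{\Gamma\eta}=\ip{\eta_A}{H_A^{-1}\eta_A}+\kappa\psi_x .
\]
Together with \eqref{eq:conj}, this proves \eqref{eq:kappa}. Substituting $s=\kappa e^{-t_x}$ in \eqref{eq:blaw}, we see that $(b_A,t_x)$ has density proportional to
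\[
 (\det H_A)^{\alpha-1}\kappa^\alpha
 \exp\Big(-\frac12\sum_{i\in A}b_i-\frac12\ip{\eta_A}{H_A^{-1}\eta_A}-\frac12\ip{\zeta}{H_A^{-1}\zeta}\Big)\,
 e^{-\alpha t_x-\kappa\cosh t_x}.
\]
This gives the conditional law. Moving the root to $x$ exchanges $\eta_A$ and $\zeta$, which changes neither $\kappa$ nor the form of this density.
\end{proof}

Let $I(a)=\int_\R e^{-at-\kappa\cosh t}\,dt$. The function $I$ is even, and integrating the $t$-derivative of the integrand gives
\begin{equation}\label{eq:bessel}
 I(a+1)-I(a-1)=\frac{2a}{\kappa}I(a).
\end{equation}
Since $\E[\psi_x^q\mid\kappa]=I(\alpha-q)/I(\alpha)$, we get $\E[\psi_x]=1$ for $\alpha=1/2$. For $\alpha=3/2$ we get
\begin{equation}\label{eq:moments}
 \E[\psi_x\mid\kappa]=\E[\psi_x^2\mid\kappa]=\frac{\kappa}{1+\kappa},\qquad
 \E[\psi_x^3]=1,\qquad \E[\Gamma(x,x)]=1-\E[\psi_x].
\end{equation}

\section{Large weights}\label{S:large}

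We first bound the resistances of the environment for deterministic weights, and then for Gamma weights. Theorem~\ref{T:main} and its corollaries follow in Section~\ref{SS:proof}.

\subsection{Bounds on the effective resistance}

Set
\[
 R_{\max}:=\max_{x\in U}R_W(o\lr x),\qquad M_q:=\max_{x\in V}\E[\psi_x^{-q}]\in[1,\infty).
\]

\begin{lemma}\label{L:ward}
For $x\in U$ and $q\geq2$,
\begin{equation}\label{eq:ward}
 \E[\psi_x^{-q}]=\E[\psi_x^{2-q}]+2(\alpha+q-1)\,\E\big[\psi_x^{2-q}R_c(o\lr x)\big].
\end{equation}
\end{lemma}

\begin{proof}
Take $a=\alpha+q-1$ in \eqref{eq:bessel}, divide by $I(\alpha)$ and average over $\kappa$. The right-hand side becomes $2a\,\E[\psi_x^{1-q}/\kappa]$, and $1/\kappa=\psi_xR_c(o\lr x)$ by \eqref{eq:kappa}.
\end{proof}

\begin{proposition}\label{P:resistance}
If $q\geq2$ and $2(\alpha+q-1)R_{\max}<1$, then
\begin{equation}\label{eq:Mq}
 M_q\leq\frac{M_{q-2}}{1-2(\alpha+q-1)R_{\max}} .
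\end{equation}
If $2(\alpha+1)R_{\max}<1$, then for all $x\in U$
\begin{equation}\label{eq:ER}
 \E[R_c(o\lr x)]\leq\frac{R_W(o\lr x)}{1-2(\alpha+1)R_{\max}} .
\end{equation}
\end{proposition}

\begin{proof}
Let $\theta$ be the unit current flow from $x$ to $o$ for the deterministic conductances $W$. Thomson's principle and H\"older's inequality give
\begin{equation}\label{eq:flow}
 \E\big[\psi_x^{2-q}R_c(o\lr x)\big]
 \leq\sum_e\frac{\theta_e^2}{W_e}\,\E\big[\psi_x^{-(q-2)}\psi_{e^-}^{-1}\psi_{e^+}^{-1}\big]
 \leq R_W(o\lr x)\,M_q .
\end{equation}
Insert this in \eqref{eq:ward} and maximize over $x$. As $\psi_o=1\leq M_{q-2}$, we obtain
\[
 M_q\leq M_{q-2}+2(\alpha+q-1)R_{\max}M_q .
\]
Since $M_q$ is finite, \eqref{eq:Mq} follows. For \eqref{eq:ER}, take $q=2$ in \eqref{eq:Mq} and \eqref{eq:flow}, and use $M_0=1$.
\end{proof}

For forests we deduce a two-sided comparison between connection probabilities and resistances. The first inequality is a bound of Mermin--Wagner type; compare \cite{BCHS21}.

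\begin{proposition}\label{P:forest}
For $x\in U$, let $p_x=\bP_G(o\lr x)$. Then $p_x^2\,R_W(o\lr x)\leq1-p_x$. If $5R_{\max}<1$, then also
\[
 1-p_x\leq\frac{p_x\,R_W(o\lr x)}{1-5R_{\max}},\qquad\text{and hence}\qquad
 p_x\geq\frac{1-5R_{\max}}{1-4R_{\max}} .
\]
\end{proposition}

\begin{proof}
Take $\alpha=3/2$, so that $p_x=\E[\psi_x]$. By \eqref{eq:moments} we have $\E[\psi_i^2]\leq1$ for all $i$, and so $\E[c_e]\leq W_e$. Dirichlet's principle, tested with the minimizer for $W$, gives $\E[1/R_c(o\lr x)]\leq1/R_W(o\lr x)$. Since $\psi_x^2=\Gamma(x,x)/R_c(o\lr x)$, the Cauchy--Schwarz inequality yields
\[
 p_x^2\leq\E[\Gamma(x,x)]\,\E[1/R_c(o\lr x)]\leq\frac{1-p_x}{R_W(o\lr x)} .
\]

The conditional mean of $t_x$ given $\kappa$ is negative, so $\E[\psi_x^{-1}\mid\kappa]\geq1$ by Jensen's inequality. Thus $\E[1/\kappa]\leq\E[R_c(o\lr x)]$. By \eqref{eq:moments} and Jensen's inequality again,
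\[
 p_x=\E\Big[\frac1{1+1/\kappa}\Big]\geq\frac1{1+\E[R_c(o\lr x)]} .
\]
Now apply \eqref{eq:ER}.
\end{proof}

\subsection{Gamma weights}

In this subsection, $X_e\sim\mathrm{Gamma}(W_e)$ are independent and expectations include the average over $X$. The first lemma compares the network $X$ with its mean $W$. Averaging the energy of a deterministic flow is not enough here, because $\E[1/X_e]=\infty$ when $W_e\leq1$.

\begin{lemma}\label{L:gamma}
If $r:=\max_eR_W(e)<1/2$, then for all distinct $x,y\in V$
\[
 \E[R_X(x\lr y)]\leq\frac{R_W(x\lr y)}{1-2r}.
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$. Let $R$ denote effective resistance for the conductances $X_e+\delta$, and let $h$ be the voltage of the unit current from $x$ to $y$ in this network. All these resistances are bounded, so $m:=\max_e\E[R(e)]$ is finite.

Let $Y\sim\mathrm{Gamma}(1)$ and $Y'\sim\mathrm{Gamma}(2)$ be independent of each other and of $X$. For $s\geq0$, Jensen's inequality gives
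\[
 \E[(1+sY)^{-2}]=\E[e^{-sYY'}]=\E[(1+sY')^{-1}]\geq(1+2s)^{-1}.
\]
The size-biased law of $X_e$ is that of $X_e+Y$. By the rank-one update formula,
\[
 \E\big[X_e(\nabla_eh)^2\big]=W_e\,\E\Big[\frac{(\nabla_eh)^2}{(1+YR(e))^2}\Big]
 \geq W_e\,\E\Big[\frac{(\nabla_eh)^2}{1+2R(e)}\Big].
\]
By \eqref{eq:pairing}, the left-hand sides sum to at most $\E[R(x\lr y)]$.

Let $\theta$ be the unit current flow from $x$ to $y$ for $W$. The second identity in \eqref{eq:pairing} and the Cauchy--Schwarz inequality give
\begin{align*}
 \E[R(x\lr y)]^2&\leq\Big(\sum_e\frac{\theta_e^2}{W_e}\,\E[1+2R(e)]\Big)
 \Big(\sum_eW_e\,\E\Big[\frac{(\nabla_eh)^2}{1+2R(e)}\Big]\Big)\\
 &\leq(1+2m)\,R_W(x\lr y)\,\E[R(x\lr y)].
\end{align*}
Hence $\E[R(x\lr y)]\leq(1+2m)R_W(x\lr y)$. Applied to the endpoints of edges, this says $m\leq(1+2m)r$, that is, $1+2m\leq1/(1-2r)$. Let $\delta\downarrow0$ and use monotone convergence.
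\end{proof}

\begin{lemma}\label{L:errw}
Given $X$, sample $t$ from \eqref{eq:env} with $\alpha=1/2$ and weights $X$, and let $c$ be the resulting conductances. If $Q:=\max_{x\in U}\E[R_X(o\lr x)]<1/3$, then for all $x\in U$
\[
 \E[R_c(o\lr x)]\leq\frac{Q}{1-3Q}.
\]
\end{lemma}

\begin{proof}
We first use the weights $X_e+\delta$ with $\delta>0$. The measure \eqref{eq:env} also has mass one when all weights are halved, which shows that
\[
 \E\Big[\exp\Big(\frac12\sum_e(X_e+\delta)(\cosh\nabla_et-1)\Big)\,\Big|\,X\Big]=2^{|U|/2}.
\]
As $|t_i|\leq\sum_e|\nabla_et|$, it follows that $M:=\max_{i\in V}\E[\psi_i^{-2}]$ is finite.

Put
\[
 \widetilde X_e=X_e\cosh\nabla_et,\qquad
 \rho_e=\frac{\cosh\nabla_et}{\psi_{e^-}\psi_{e^+}}=\frac{\psi_{e^-}^{-2}+\psi_{e^+}^{-2}}{2}.
\]
Then $c_e\geq\widetilde X_e/\rho_e$ and $\E[\rho_e]\leq M$. Since \eqref{eq:env} has mass one for every $X$, the conditional density of $\widetilde X$ given $t$ is proportional to
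\[
 D(c)^{1/2}\prod_e\widetilde X_e^{\,W_e-1}e^{-\widetilde X_e}.
\]
For fixed $t$, the factor $D(c)^{1/2}$ is increasing in $\widetilde X$, whereas $R_{\widetilde X/\rho}(o\lr x)$ is non-increasing. By Harris' inequality, these two functions are negatively correlated under the product Gamma law.

Let $X'$ be a copy of $X$ independent of $t$, and let $\theta'$ be the unit current flow from $x$ to $o$ for $X'$. We conclude that
\[
 \E[R_c(o\lr x)]\leq\E[R_{X'/\rho}(o\lr x)]
 \leq\sum_e\E\Big[\frac{(\theta_e')^2}{X_e'}\Big]\E[\rho_e]\leq QM .
\]
Averaging \eqref{eq:ward} with $q=2$ over $X$ now gives $M\leq1+3QM$. This proves the bound for the weights $X+\delta$. The expectation in question is the integral over $(X,t)$ of a nonnegative function that is continuous in $\delta$, so Fatou's lemma gives the bound for $\delta=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main} and its corollaries}\label{SS:proof}

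\begin{proof}[Proof of Theorem~\ref{T:main}]
Part~\ref{T:gas} is Proposition~\ref{P:forest} on $G_n$ with root $\partial$, where $R_{\max}\leq R_*$.

For parts~\ref{T:vrjp} and~\ref{T:errw}, consider the environment on $G_n$ with $\alpha=1/2$ and root $\partial$. We use the weights $W$ for the VRJP and the weights $X$ for the ERRW. Under the respective hypotheses, \eqref{eq:ER} and Lemmas~\ref{L:gamma} and~\ref{L:errw} give $\E[R_c(x\lr\partial)]\leq C$ for all $n$ and $x\in V_n$, where
\[
 C=\frac{R_*}{1-3R_*}\quad\text{for the VRJP},\qquad
 C=\frac{R_*}{1-3R_*-2r_*}\quad\text{for the ERRW}.
\]
By the last assertion of Lemma~\ref{L:two}, the same bound holds with the root at $x$. With this root $\psi_x=1$, and each $\psi_j$ has mean one given the weights. So the total conductance $c(x)$ at $x$ has mean $W(x):=\sum_jW_{xj}$.

Start the process at $x$, and let $N_n$ count its visits to $x$ before it leaves $V_n$. Up to that time it has the same law as the process on $G_n$ stopped at $\partial$. Given the environment of Theorem~\ref{T:ST}, the mean of $N_n$ is $c(x)R_c(x\lr\partial)$. The Jensen and Cauchy--Schwarz inequalities give
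\[
 \E\big[\sqrt{N_n}\big]\leq\E\big[\sqrt{c(x)R_c(x\lr\partial)}\big]\leq\sqrt{C\,W(x)} .
\]
By monotone convergence, $x$ is almost surely visited finitely often. By Theorem~\ref{T:ST}~iii), so is every other vertex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:transitive}]
The resistance $R_1(x\lr\infty)$ for unit weights does not depend on $x$. If it is finite, then $R_*=R_1(x\lr\infty)/\beta<1/7$ for large $\beta$, and Theorem~\ref{T:main} applies. If it is infinite, then both walks are recurrent by \cite{Pou24}, and Proposition~\ref{P:forest} gives
\[
 \bP_{G_n}(x\lr\partial)\leq R_W^{G_n}(x\lr\partial)^{-1/2}\longrightarrow0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:lattice}]
Here $R_*=R_d/\beta$. With unit weights the resistance across an edge of $\Z^d$ is $1/d$, and merging vertices can only lower it. Hence $r_*\leq1/(d\beta)$, and the table follows from Theorem~\ref{T:main}. For the last sentence, note that $R_d$ is non-increasing in $d$ by Rayleigh's principle.
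\end{proof}

\section{High dimension}\label{S:high}

We now work on the wired graph $G_n$ of $\Z^d$, with root $\partial$, weights $\lambda/(2d)$ and $\alpha=3/2$. Set $\psi_y=1$ for $y\notin V_n$, and write $p_y=\E[\psi_y]$. For $x\in V_n$ we have $p_x=\bP_{G_n}(x\lr\partial)$, and we define
\[
 \bar\psi_x=\frac1{2d}\sum_{y\sim x}\psi_y,\qquad \bar p_x=\E[\bar\psi_x],\qquad
 \sigma_x^2=\E\ip{\mu}{\Gamma\mu}.
\]
Here $\mu=\mu^x\in\R^{V_n}$ equals $1/(2d)$ at the neighbors of $x$ and vanishes elsewhere. Note that $b_x=\lambda\bar\psi_x/\psi_x$, and that $\bar\psi_x-\ip{\mu}{\psi}$ is a nonnegative constant.

\subsection{Concentration of the weight around a vertex}

By \eqref{eq:conj}, $\ip{\mu}{\Gamma\mu}$ is the energy of a current emitted by the neighbors of $x$. We first show that this energy is small.

\begin{lemma}\label{L:sigma}
Let $d\geq3$ and $\chi_d=(2d)^{-1/2}+(g_d-1)^{1/2}$. Then $\sigma_x^2\leq M_6^{1/3}\chi_d^2/\lambda$.
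\end{lemma}

\begin{proof}
Let $\theta^y$ be the unit current flow from $y$ to $\partial$ for unit conductances. We use the flow $\sum_y\mu_y\psi_y\theta^y$ in \eqref{eq:thomson}. Since $\E[\psi_y^3]=1$, the inequalities of H\"older and Minkowski give
\[
 \sigma_x^2\leq\frac{2d}{\lambda}\sum_e\E\bigg[\frac{(\sum_y\mu_y\psi_y\theta^y_e)^2}{\psi_{e^-}\psi_{e^+}}\bigg]
 \leq\frac{2d}{\lambda}\,M_6^{1/3}\,\Big\|\sum_y\mu_y|\theta^y|\Big\|^2,
\]
where $\|\cdot\|$ is the $\ell^2$ norm on edges.

Let $\varphi^y$ send $1/(2d)$ out of $y$ along each of its $2d$ edges, and vanish on all other edges. Then $\ip{\theta^y}{\varphi^y}=\|\varphi^y\|^2=1/(2d)$, and so
\[
 \|\theta^y-\varphi^y\|^2=\|\theta^y\|^2-\frac1{2d}\leq\frac{g_d-1}{2d}.
\]
No two neighbors of $x$ are adjacent, so their flows $\varphi^y$ have disjoint supports and $\|\sum_y\mu_y|\varphi^y|\|\leq1/(2d)$. The triangle inequality gives $\|\sum_y\mu_y|\theta^y|\|\leq\chi_d/\sqrt{2d}$.
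\end{proof}

The function $\log\det H$ is concave, and $\ip{v}{H^{-1}v}=\sup_u\{2\ip{v}{u}-\ip{u}{Hu}\}$ is jointly convex in $(v,H)$. Thus for $\alpha=3/2$ the density \eqref{eq:blaw} is jointly log-concave in $(b,\eta)$. We combine this with Pr\'ekopa's theorem \cite{Pre73}, which states that integrating out some of the variables of a log-concave function leaves a log-concave function.

The first part of the next lemma reflects the log-concavity of $Z$, which is known from \cite{ALOV24,BH20}. The second part bounds the lower tail of a convex function through a concavity property of its distribution function, an idea found in \cite{PV18}.

\begin{lemma}\label{L:conc}
There is an absolute constant $C_0$ such that the following holds.
\begin{enumerate}[label=\roman*)]
\item We have $\Var(\bar\psi_x)\leq\sigma_x^2$.
\item If $\lambda\geq1$ and $8\sigma_x^2\leq4^{-13}\bar p_x^{\,2}$, then $\E[\psi_x^{-6}]\leq C_0e^{\lambda/2}\bar p_x^{\,-6}$.
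\end{enumerate}
\end{lemma}

\begin{proof}
Replace $\eta$ by $\eta+s\mu$ in \eqref{eq:blaw} and integrate over $b$. By Pr\'ekopa's theorem,
\[
 s\longmapsto\log\E\Big[\exp\Big(-s\ip{\mu}{\psi}-\frac{s^2}{2}\ip{\mu}{\Gamma\mu}\Big)\Big]
\]
is concave on $[0,\infty)$. Its second derivative from the right at $0$ is $\Var(\bar\psi_x)-\sigma_x^2$, which proves i).

By \eqref{eq:paths} and \eqref{eq:conj}, $\bar\psi_x$ is a sum of monomials in the variables $1/b_i$ with nonnegative coefficients. Hence $\log\bar\psi_x$ is convex in $b$. Its epigraph is then convex, and Pr\'ekopa's theorem shows that $s\mapsto\P(\log\bar\psi_x\leq s)$ is log-concave. In particular, the sequence $F_k=\P(\bar\psi_x\leq2\bar p_x4^{-k})$ is log-concave.

Markov's inequality gives $F_0\geq1/2$, and Chebyshev's inequality with i) gives $F_1\leq4\sigma_x^2/\bar p_x^{\,2}$. Therefore $F_k\leq(F_1/F_0)^k\leq4^{-13k}$, and
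\begin{equation}\label{eq:barneg}
 \E[\bar\psi_x^{-12}]\leq(2\bar p_x)^{-12}\sum_{k\geq0}4^{12(k+1)}4^{-13k}
 =\frac43\Big(\frac2{\bar p_x}\Big)^{12}.
\end{equation}

Next, let $W'$ be obtained by multiplying the weights of the edges at $x$ by $2^{-1/2}$, and substitute $b_x'=b_x/2$. This multiplies the row and the column of $H$ indexed by $x$, as well as $\eta_x$, by $2^{-1/2}$. So $\ip{\eta}{\Gamma\eta}$ is unchanged, while $\det H$ and $db$ are both halved. Lemma~\ref{L:potential} and Theorem~\ref{T:BCHS} give
\[
 \E[e^{b_x/4}]=2^{3/2}e^{\sum_e(W_e-W_e')}\,\frac{Z(W')}{Z(W)}\leq3e^{\lambda}.
\]
Thus $\E[b_x^{12}]$ is at most an absolute constant times $e^\lambda$. Since $\psi_x^{-1}=b_x/(\lambda\bar\psi_x)$, part ii) follows from \eqref{eq:barneg} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{T:high} via a mean-field equation}

Let $f(s)=s/(1+s)$.

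\begin{lemma}\label{L:meanfield}
For every $x\in V_n$ we have $f(\lambda\bar p_x)-2\lambda\sigma_x\leq p_x\leq f(\lambda\bar p_x)$.
\end{lemma}

\begin{proof}
The identity $(H\Gamma)(x,x)=1$ reads $b_x\Gamma(x,x)=1+\lambda(\Gamma\mu)(x)$. By \eqref{eq:kappa}, its left-hand side is $\lambda\bar\psi_x/\kappa$. Hence
\[
 \kappa=\frac{\lambda\bar\psi_x}{1+\lambda(\Gamma\mu)(x)} .
\]
Recall from \eqref{eq:moments} that $p_x=\E[f(\kappa)]$. The entries of $\Gamma$ are nonnegative and $f$ is increasing and concave, which gives the upper bound.

For $s,z\geq0$ we have $f(s/(1+z))\geq f(s)-z$, and $f$ is $1$-Lipschitz. Therefore
\[
 p_x\geq f(\lambda\bar p_x)-\lambda\,\E|\bar\psi_x-\bar p_x|-\lambda\,\E[(\Gamma\mu)(x)].
\]
The first expectation is at most $\sigma_x$ by Lemma~\ref{L:conc}~i). So is the second, because $(\Gamma\mu)(x)^2\leq\Gamma(x,x)\ip{\mu}{\Gamma\mu}$ and $\E[\Gamma(x,x)]\leq1$.
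\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:high}~\ref{T:high_up}]
Let $u_0=1$ and $u_{k+1}=f(\lambda u_k)$. By Lemma~\ref{L:meanfield} and induction, $p_x\leq u_k$ whenever $x$ is at distance at least $k$ from $\Z^d\setminus V_n$. The sequence $u_k$ decreases to $\max\{0,1-1/\lambda\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:high}~\ref{T:high_low}]
We use a continuity argument in $\lambda$. Fix $\varepsilon\in(0,1/4)$ and set
\[
 \lambda_0=\frac1{1-2\varepsilon},\qquad \lambda_1=\frac{52}{\varepsilon},\qquad
 K=\max\big\{8,\ 2C_0e^{\lambda_1/2}\varepsilon^{-6}\big\}.
\]
Below, $d$ is large depending only on $\varepsilon$; in particular $g_d\leq2$. We show that $p_x\geq1-1/\lambda-2\varepsilon$ for all $\lambda$, $n$ and $x$. This is trivial for $\lambda\leq\lambda_0$.

If $\lambda\geq\lambda_1$, then $R_{\max}\leq g_d/\lambda\leq\varepsilon/26$. Proposition~\ref{P:forest} gives $p_x\geq1-\varepsilon$, and \eqref{eq:Mq} with $q=2,4,6$ gives $M_6\leq8$.

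Now fix $n$, and let $J$ be the set of $\lambda\in[\lambda_0,\lambda_1]$ at which
\begin{equation}\label{eq:boot}
 p:=\min_{x\in V_n}p_x\geq\varepsilon\qquad\text{and}\qquad M_6\leq K .
\end{equation}
Both quantities are continuous in $\lambda$, so $J$ is closed, and we have just seen that $\lambda_1\in J$.

Let $\lambda\in J$. Then $\bar p_x\geq p\geq\varepsilon$ for all $x$, and Lemma~\ref{L:sigma} gives $\sigma_x\leq K^{1/6}\chi_d$. As $\chi_d\to0$, Lemma~\ref{L:conc}~ii) applies for large $d$ and yields $M_6\leq K/2$. At a vertex where the minimum $p$ is attained, Lemma~\ref{L:meanfield} gives
\[
 p\geq f(\lambda p)-2\lambda K^{1/6}\chi_d .
\]
Multiplying by $(1+\lambda p)/(\lambda p)$, we obtain for large $d$
\begin{equation}\label{eq:improved}
 p\geq1-\frac1\lambda-\frac{2(1+\lambda_1)K^{1/6}\chi_d}{\varepsilon}
 \geq1-\frac1\lambda-\frac\varepsilon2>\varepsilon .
\end{equation}
Thus both inequalities in \eqref{eq:boot} are strict on $J$, and $J$ is relatively open. It follows that $J=[\lambda_0,\lambda_1]$, so \eqref{eq:improved} holds on the whole interval.
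\end{proof}

\end{document}
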